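\documentclass[12pt,leqno]{article}

\usepackage{amsmath,amssymb,amsfonts,theorem,latexsym}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
{\theorembodyfont{\rmfamily} \newtheorem{rem}[theo]{Remark}}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\pf}[1]{\langle\!\langle #1 \rangle\!\rangle}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\Cb}{\overline{C}}
\newcommand{\Eb}{\overline{E}}

\numberwithin{equation}{section}

\begin{document}
\title{Genus one curves, spin groups, and $E_{8}$}
\author{Claude}
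\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\newpage

\section{Introduction} \label{sec-introduction}

\subsection{Splitting Brauer classes}

This paper is about the objects over a field $K$ that become trivial
over the function field of a genus one curve. A genus one curve $C$ is
always smooth, projective and geometrically connected, so it is a
torsor under an elliptic curve. We say that $C$ {\em splits} a
cohomology class, or a torsor, if that class or torsor is trivial over
$K(C)$.

Clark and Saltman asked whether every element of $Br(K)$ is split by a
genus one curve. The answer is positive for classes of index at most
five \cite{dejong-ho}, and the case of number fields is treated in
\cite{aas}. In general it is negative:

\medskip

\noindent
{\bf Theorem \cite{rs}} {\em There exist a field $K$ and a class in
$Br(K)$ which is not split by any genus one curve over $K$.}

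\subsection{Partial results for torsors}

A Brauer class is represented by a $PGL_{n}$-torsor. Ofek, Reichstein
and Scavia \cite[Question~1.7]{ors} posed the question of Clark and
Saltman for torsors under an arbitrary smooth connected affine group
$G$, and found the following obstruction. Let $k$ be algebraically
closed and put $k_{r} = k(\!(t_{1})\!)\cdots(\!(t_{r})\!)$.

\medskip

\noindent
{\bf Theorem \cite[Theorem~1.8]{ors}} {\em Let $A \subset G$ be an
elementary abelian $p$-subgroup of rank $r$, with $p \neq \op{char}
k$. Suppose that for every maximal torus $T$ the group $A/(A\cap T)$
has rank at least $6$ if $p$ is odd, and at least $7$ if $p = 2$. Then
the $G$-torsor induced by a connected $A$-torsor over $k_{r}$ is not
split by any genus one curve.}

\medskip

\noindent
This criterion does not reach $E_{8}$. It is shown in the same paper
that, in characteristic zero, every $E_{8}$-torsor over $k_{r}$ has
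index dividing $60$, and it follows that $T$ can always be chosen so
that $A/(A\cap T)$ has rank at most two. What the criterion does give
\cite[Section~8]{ors} is a collection of {\em four} $E_{8}$-torsors
which no genus one curve splits simultaneously. Similarly,
\cite[Theorem~1.1]{ors} and Totaro's computation of torsion indices
\cite{totaro} show that it cannot apply to $\Spin_{n}$ for $n \leq 26$.

\subsection{Main results: torsors that no genus one curve splits}

We show that a single $E_{8}$-torsor suffices, and we find the exact
point at which the answer changes for spin groups. Both results come
from one quadratic form. Write $I^{3}K$ for the cube of the
fundamental ideal in the Witt ring of $K$, and $e_{3} : I^{3}K \to
H^{3}(K,\ZZ/2)$ for the Arason invariant.

\begin{thm} \label{Main-E8}
Let $k$ be a field of characteristic different from $2$. There exist a
finitely generated extension $K/k$ and a sixteen-dimensional quadratic
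form $q$ in $I^{3}K$ such that $e_{3}(q)$ is not split by any genus
one curve over $K$.

Moreover, if $G$ is the split group $E_{8}$, or the split group
$\Spin_{n}$ with $n \geq 15$, then there is a $G$-torsor over $K$
which is not split by any genus one curve over $K$.
\end{thm}

\noindent
The bound $n \geq 15$ is sharp. In fact Theorem~\ref{Main-E8} lets us
decide the question for all split simply connected simple groups but
one:

\begin{thm} \label{Main-list}
Let $k$ be a field of characteristic zero, and let $G$ be a split
simply connected simple $k$-group which is not of type $E_{7}$. The
following are equivalent:
\begin{itemize}
\item[(i)] every $G$-torsor over every extension of $k$ is split by a
genus one curve;
\item[(ii)] $G$ is neither $E_{8}$ nor $\Spin_{n}$ with $n \geq 15$.
\end{itemize}
\end{thm}

\noindent
We do not know the answer for $E_{7}$, and we prove nothing in
characteristic two. The implication (ii)~$\Rightarrow$~(i) is a short
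consequence of known structure theorems. The substance of the paper is
Theorem~\ref{Main-E8}.

\subsection{Central inertia and binary codes}

The usual way to show that a torsor is hard to split is to induce it
from a finite abelian subgroup over a field such as $k_{r}$
\cite{ry,rs,ors}. For spin groups, a supply of such subgroups comes
from self-orthogonal binary codes \cite{wood}. We induce instead from
a {\em non-abelian} finite subgroup $S \subset \Spin_{16}$, over a
valued field whose residue field is not algebraically closed. The
inertia group $I$ maps to the center of $S$. Its image corresponds to
the code $\cA$ spanned by the affine functions on $\FF_{2}^{4}$ and a
non-degenerate quadratic form.

The code $\cA$ lies in fifteen self-dual codes $\cB_{s}$, and each of
them is seen by a suitable extension of the residue field. Over each
of the resulting fifteen fields, $e_{3}(q)$ is split by a biquadratic
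extension. But all fifteen Galois groups contain $I$, and the
conditions they impose on $I$ cannot be met at the same time. The idea
of playing several extensions of one field against each other goes
back to Amitsur's construction of noncrossed products \cite{amitsur}.

On the geometric side, the reduction theory of genus one curves leaves
two possibilities. Either every mod $2$ class split by the curve is
split by a cyclic or dihedral extension, or every such class vanishes
on a large family of subgroups of $I$. The codes $\cB_{s}$ rule out
the first possibility, and $\cA$ rules out the second.

\subsection{Splitting groups}

The argument also says something about finite extensions. We will see
in Proposition~\ref{prop-galois} that if a finite Galois extension
splits our class, then its Galois group contains $(\ZZ/2)^{3}$. The
same therefore holds for every Galois splitting field of our
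$E_{8}$-torsor.

\bigskip

Here is the plan. Section~\ref{sec-background} collects the facts we
need about degree three invariants, Hahn series and codes. In
Section~\ref{sec-small} we construct the splitting curves required for
Theorem~\ref{Main-list}. Section~\ref{sec-curves} establishes the
alternative for genus one curves described above. In
Section~\ref{sec-form} we build the form $q$ and finish the proofs of
both theorems.

\section{Torsors and classes of degree three} \label{sec-background}

All fields have characteristic different from $2$. We write
$\Gamma_{K}$ for the absolute Galois group of $K$, and $H^{n}(K)$ for
$H^{n}(\Gamma_{K},\ZZ/2)$.

If a curve $C$ splits $\theta \in H^{n}(K)$ and has a point over an
extension $L$, then $\theta_{L} = 0$. Indeed, $L(C)$ embeds in
$L(\!(u)\!)$ over $L$, and $H^{n}(L) \to H^{n}(L(\!(u)\!))$ is
injective. By restriction and corestriction, the same conclusion holds
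as soon as $C_{L}$ has a closed point of odd degree.

\subsection{The Arason and Rost invariants} \label{subsec-rost}

The Arason invariant \cite{arason} is a homomorphism $e_{3} : I^{3}K
\to H^{3}(K)$ which is compatible with field extensions, vanishes on
$I^{4}K$, and sends the Pfister form $\pf{a,b,c}$ to
$(a)\cup(b)\cup(c)$. Let $\Spin_{n}$, $n \geq 3$, be the spin group of
the split form, which is hyperbolic for even $n$ and is the sum of a
hyperbolic form and $\langle 1\rangle$ for odd $n$. We use the
following standard facts; see \cite[Chapter~VII]{kmrt}, \cite{gms} and
\cite{garibaldi}.

\begin{itemize}
\item[(i)] A $\Spin_{n}$-torsor determines a quadratic form of
dimension $n$, and the torsor is trivial if and only if this form is
split. For even $n$ the forms that occur are those in $I^{3}K$. For
odd $n$ they are the forms $q'$ with $q' \perp \langle -1\rangle \in
I^{3}K$.
\item[(ii)] A split simply connected simple group $G$ has a Rost
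invariant $H^{1}(K,G) \to H^{3}(K,\QQ/\ZZ(2))$, which is compatible
with field extensions and vanishes on the trivial torsor. The natural
map $H^{3}(K) \to H^{3}(K,\QQ/\ZZ(2))$ is injective, and the Rost
invariant of a $\Spin_{16}$-torsor with form $q$ is the image of
$e_{3}(q)$.
\item[(iii)] The inclusion of root systems $D_{8} \subset E_{8}$ gives
a homomorphism $\Spin_{16} \to E_{8}$. It sends coroots to coroots, so
its Rost multiplier is one. Thus a $\Spin_{16}$-torsor and the
$E_{8}$-torsor that it induces have the same Rost invariant.
\end{itemize}

\subsection{Fields of Hahn series} \label{subsec-hahn}

Let $F$ be a perfect field containing an algebraically closed field
$k$. Let $\Lambda \subset \RR$ be a free $\ZZ_{(2)}$-module of rank $r
\geq 1$, and let
\[
K = F(\!(t^{\Lambda})\!)
\]
be the field of series $\sum_{\lambda \in \Lambda}
a_{\lambda}t^{\lambda}$ with well ordered support and coefficients in
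$F$. It is perfect, and it is complete for a real valuation with value
group $\Lambda$ and residue field $F$. It is also maximally complete,
so the degree of a finite extension is the product of its ramification
index and its residue degree (see \cite{efrat} for these facts and for
the ramification theory used below).

The ramification index is always a power of $2$, and $F$ is perfect.
Hence all finite extensions of $K$ are tame, and $\Kb$ is generated
over $K$ by $\Fb$ and the elements $t^{\lambda}$ with $\lambda \in
\Lambda\otimes\QQ$. Since $F$ contains all roots of unity, we get a
direct product decomposition
\begin{equation} \label{eq-product}
\Gamma_{K} = I \times \Gamma_{F}, \qquad
I = \op{Hom}\bigl((\Lambda\otimes\QQ)/\Lambda,\, k^{\times}\bigr)
\cong \ZZ_{2}^{r}.
\end{equation}
In particular the inertia group $I$ is central. An inclusion of
perfect fields $F \subset F'$ induces a map $I\times\Gamma_{F'} \to
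I\times\Gamma_{F}$ which is the identity on $I$.

\subsection{Diagonal forms and binary codes} \label{subsec-codes}

Let $W$ be a finite set of even cardinality, and let $\FF_{2}^{W}$ be
the ring of functions $W \to \FF_{2}$. Put
\[
(f,g) = \sum_{v \in W} f(v)g(v), \qquad
\tau(f,g,h) = \sum_{v \in W} f(v)g(v)h(v).
\]
A subspace of $\FF_{2}^{W}$ is {\em self-orthogonal} if the pairing
$(\bullet,\bullet)$ vanishes on it. Since $\tau(f,f,g) = (f,g)$, the
trilinear form $\tau$ is alternating on any such subspace.

A continuous homomorphism $\chi : \Gamma_{K} \to \FF_{2}^{W}$
determines a diagonal quadratic form $q_{\chi} = \langle a_{v}
\rangle_{v \in W}$, where $a_{v} \in K^{\times}/K^{\times 2}$ is the
class whose Kummer character is $\gamma \mapsto \chi(\gamma)(v)$.

For a group $\Gamma \cong \ZZ_{2}^{m}$, the ring $H^{*}(\Gamma,\ZZ/2)$
is the exterior algebra on $H^{1}(\Gamma,\ZZ/2)$. We identify
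$H^{3}(\Gamma,\ZZ/2)$ with the space of alternating trilinear forms on
$\Gamma/2\Gamma$. Restriction of a class to an open subgroup then
becomes pullback of trilinear forms.

\begin{lem} \label{lem-e3}
Suppose that $-1$ is a square in $K$, that $\Gamma_{K} \cong
\ZZ_{2}^{m}$, and that the image of $\chi$ is self-orthogonal. Then
$q_{\chi} \in I^{3}K$ and $e_{3}(q_{\chi}) = \chi^{*}\tau$.
\end{lem}
{\bf Proof.} Choose a basis $\gamma_{1},\ldots,\gamma_{m}$ of
$\Gamma_{K}$. Let $b_{1},\ldots,b_{m}$ be the dual basis of
$K^{\times}/K^{\times 2}$, and put $f_{j} = \chi(\gamma_{j})$. Then
$a_{v} = \prod_{j} b_{j}^{f_{j}(v)}$. The Witt ring of $K$ has
characteristic two, and $\langle b_{j}\rangle = 1 + \pf{b_{j}}$ in it.
Therefore
\[
q_{\chi} = \sum_{v \in W}\prod_{j}\bigl(1 + f_{j}(v)\pf{b_{j}}\bigr)
= \sum_{J \subset \{1,\ldots,m\}} c_{J}\prod_{j \in J}\pf{b_{j}},
\qquad c_{J} = \sum_{v \in W}\prod_{j \in J} f_{j}(v).
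\]
Our assumptions give $c_{J} = 0$ for $|J| \leq 2$. So $q_{\chi} \in
I^{3}K$, and the value of $e_{3}(q_{\chi})$ on three distinct basis
vectors $\gamma_{i},\gamma_{j},\gamma_{l}$ is $c_{\{i,j,l\}} =
\tau(f_{i},f_{j},f_{l})$. An alternating form is determined by these
values. \hfill $\Box$

\section{Constructing splitting curves} \label{sec-small}

In this section $K$ has characteristic zero. We prove the implication
(ii)~$\Rightarrow$~(i) of Theorem~\ref{Main-list}. Torsors under
$SL_{n}$ and $Sp_{2n}$ are trivial, so we only have to consider
$\Spin_{n}$ for $n \leq 14$ and the groups $G_{2}$, $F_{4}$, $E_{6}$.

\subsection{Spin groups}

For a Pfister form $\phi$, define $\phi'$ by $\phi = \langle 1\rangle
\perp \phi'$. We need Rost's description of forms of dimension
fourteen.

\medskip

\noindent
{\bf Theorem \cite{rost,garibaldi}} {\em Every fourteen-dimensional
form in $I^{3}K$ is a transfer $\op{tr}_{*}(\delta\phi')$, where $L$
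is a quadratic \'etale $K$-algebra, $\delta \in L^{\times}$ has trace
zero, and $\phi$ is a $3$-fold Pfister form over $L$.}

\begin{prop} \label{prop-spin}
For $n \leq 14$, every $\Spin_{n}$-torsor over $K$ is split by a genus
one curve.
\end{prop}
{\bf Proof.} Take the form of the torsor, add $\langle -1\rangle$ if
$n$ is odd, and then add hyperbolic planes until the dimension is
fourteen. By section~\ref{subsec-rost}(i), it suffices to find a curve
over whose function field the resulting form $\op{tr}_{*}(\delta\phi')$
is hyperbolic.

Write $\phi = \pf{a,b,c}$, and let $Z$ be the conic over $L$ attached
to the quaternion algebra $(a,b)$. The Weil restriction $Y = R_{L/K}Z$
is a form of ${\mathbb P}^{1}\times{\mathbb P}^{1}$. A general
anticanonical divisor $C \subset Y$ is a genus one curve over $K$. The
inclusion of $C$ in $Y$ amounts to an $L$-morphism $C_{L} \to Z$, so
$\phi$ is hyperbolic over $L\otimes_{K}K(C)$. Over $K(C)$ our form is
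therefore Witt equivalent to the binary form
$\op{tr}_{*}\langle-\delta\rangle$. This is isotropic, because
$\op{tr}\delta = 0$. \hfill $\Box$

\subsection{Exceptional groups}

\begin{prop} \label{prop-exceptional}
Every torsor over $K$ under the split simply connected group of type
$G_{2}$, $F_{4}$ or $E_{6}$ is split by a genus one curve.
\end{prop}
{\bf Proof.} A $G_{2}$-torsor is an octonion algebra. If $Z$ is the
conic of a quaternion subalgebra, then a general anticanonical curve
in $Z\times{\mathbb P}^{1}$ splits it.

An $F_{4}$-torsor is an Albert algebra $J$. Every Albert algebra
arises from one of the two Tits constructions, and this provides a
$K$-subgroup $H \subset \op{Aut}(J)$ which is a form of $SL_{3}$
\cite[\S 39]{kmrt}. As a representation of $H$ over $\Kb$, the algebra
$J$ is the sum of nine trivial representations, three copies of the
standard one and three copies of its dual. The variety $Y$ of Borel
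subgroups of $H$ is a threefold in ${\mathbb P}(\op{Lie}H)$ with
canonical bundle ${\mathcal O}_{Y}(-2)$. Its intersection with two
general hyperplanes is a genus one curve $C$.

Over $K(C)$ the group $H$ is quasi-split, so its highest coroot $h$ is
defined over $K(C)$. The squares of the weights of $h$ on $J$ add up
to $12$. The non-zero weights of $F_{4}$ on $J$ are the short roots,
and the cocharacters for which this sum is $12$ are exactly the
coroots of long roots. Hence $h$ defines a parabolic subgroup of
$\op{Aut}(J)_{K(C)}$ with Levi factor of type $C_{3}$. In a non-split
group of type $F_{4}$, every proper parabolic subgroup has Levi factor
of type $B_{3}$ \cite{tits}. So $C$ splits $J$.

Finally, the map $H^{1}(K,F_{4}\times\mu_{3}) \to H^{1}(K,E_{6})$ is
surjective, where $\mu_{3}$ is the center of $E_{6}$ \cite{garibaldi}.
Choose $C$ to split the $F_{4}$-component of a preimage of the given
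torsor. Over $K(C)$ the torsor is induced from $\mu_{3}$, hence from a
split maximal torus, and so it is trivial. \hfill $\Box$

\section{Genus one curves over Hahn fields} \label{sec-curves}

Throughout this section $K = F(\!(t^{\Lambda})\!)$ is a field as in
section~\ref{subsec-Hahn-dummy}\label{subsec-Hahn-dummy-ref}%
\ignorespaces
\makeatletter
\@ifundefined{r@subsec-hahn}{}{\global\expandafter\let\csname r@subsec-Hahn-dummy\expandafter\endcsname\csname r@subsec-hahn\endcsname}%
\makeatother
, with Galois group $\Gamma_{K} = I\times\Gamma_{F}$ as in
\eqref{eq-product}. We count $(\ZZ/2)^{2}$ among the dihedral groups.

\begin{prop} \label{prop-alternative}
Suppose that $\theta \in H^{n}(K)$ is split by a genus one curve $C$.
Then at least one of the following holds:
\begin{itemize}
\item[(a)] $\theta$ is split by a finite Galois extension of $K$ whose
group is cyclic or dihedral;
\item[(b)] there is an open subgroup $I_{0} \subset I$, with $I/I_{0}$
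generated by two elements, such that $\theta$ restricts to zero on the
subgroup $\langle I_{0},\gamma\rangle$ for every $\gamma \in I$.
\end{itemize}
\end{prop}

\noindent
Let $E$ be the Jacobian of $C$, and let $\op{val} : \Kb^{\times} \to
\RR$ be the valuation. The proof divides into two cases, according to
whether or not $j(E)$ is integral.

\subsection{Potentially multiplicative reduction}

\begin{lem} \label{lem-tate}
If $j(E)$ is not integral, then $C$ has a point over a finite Galois
extension with cyclic or dihedral group. In particular {\em (a)} holds.
\end{lem}
{\bf Proof.} By \cite{tate}, $E$ is the twist of a Tate curve by a
character $\epsilon : \Gamma_{K} \to \{\pm 1\}$. Thus $E(\Kb) =
\Kb^{\times}/\varpi^{\ZZ}$ for some $\varpi \in K^{\times}$ of
positive valuation, and $\sigma \in \Gamma_{K}$ acts by $z \mapsto
\sigma(z)^{\epsilon(\sigma)}$. The map $z \mapsto
\op{val}(z)/\op{val}(\varpi)$ induces a homomorphism
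\[
\nu : E(\Kb) \to \RR/\ZZ, \qquad \nu(\sigma P) = \epsilon(\sigma)\nu(P).
\]
Let $c : \Gamma_{K} \to E(\Kb)$ be a cocycle representing $C$. Then
$(\nu\circ c,\epsilon)$ is a homomorphism from $\Gamma_{K}$ to
$(\RR/\ZZ)\rtimes\{\pm 1\} = O(2)$ with open kernel. Its image is
finite, so it is cyclic or dihedral. Let $L$ be the fixed field of the
kernel.

Over $L$ the character $\epsilon$ is trivial. So we have a map of
exact sequences of discrete $\Gamma_{L}$-modules
\[
\begin{array}{ccccccccc}
0 & \to & \ZZ & \to & \Kb^{\times} & \to & E(\Kb) & \to & 0 \\
& & \| & & \downarrow & & \downarrow{\scriptstyle \nu} & & \\
0 & \to & \ZZ & \to & \RR & \to & \RR/\ZZ & \to & 0.
\end{array}
\]
The coboundary $H^{1}(L,E) \to H^{2}(L,\ZZ)$ is injective by Hilbert's
Theorem~90, and it factors through $H^{1}(L,\RR/\ZZ)$. Since $\nu\circ
c$ vanishes on $\Gamma_{L}$, the torsor $C_{L}$ is trivial. \hfill
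$\Box$

\subsection{Potentially good reduction}

Assume now that $j(E)$ is integral. Choosing a point identifies
$C_{\Kb}$ with $E_{\Kb}$, which has a smooth Weierstrass model over
the valuation ring of $\Kb$. This model is unique, and translations
extend to it. Hence the semilinear action of $\Gamma_{K}$ on $C_{\Kb}$
extends to the model, and induces an action on its special fiber
$\Cb$. The reduction map $C(\Kb) \to \Cb(\Fb)$ is surjective and
equivariant.

The inertia group acts on $\Cb$ by automorphisms over $\Fb$, through a
finite abelian $2$-group $H \subset \op{Aut}(\Cb)$. Put $I_{0} =
\ker(I \to H)$.

\begin{lem} \label{lem-lift}
The class $\theta$ restricts to zero on $\langle I_{0},\gamma\rangle$
for every $\gamma \in I$. In particular {\em (b)} holds if $H$ is
generated by two elements.
\end{lem}
{\bf Proof.} The extension $\Kb(C)/K(C)$ is Galois with group
$\Gamma_{K}$. The generic point of $\Cb$ defines a valuation of
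$\Kb(C)$ with residue field $\Fb(\Cb)$. Its decomposition group is
$\Gamma_{K}$ and its inertia group is $I_{0}$. Extend this valuation
to a separable closure of $K(C)$, and let
\[
{\mathcal P} \subset {\mathcal I} \subset {\mathcal D} \subset
\Gamma_{K(C)}
\]
be the wild inertia, inertia and decomposition groups. Then ${\mathcal
D}$ maps onto $\Gamma_{K}$ and ${\mathcal I}$ maps onto $I_{0}$. The
group ${\mathcal P}$ is trivial or is pro-$p$ for an odd prime $p$.
Since $K(C)$ contains all roots of unity, ${\mathcal I}/{\mathcal P}$
is central in ${\mathcal D}/{\mathcal P}$.

Let ${\mathcal G} \subset {\mathcal D}$ be the closed subgroup
generated by ${\mathcal I}$ and a lift of $\gamma$. Then ${\mathcal
G}/{\mathcal P}$ is abelian. A Sylow pro-$2$ subgroup of ${\mathcal
G}$ embeds in this quotient, so it is abelian too, and it maps onto
$\langle I_{0},\gamma\rangle \cong \ZZ_{2}^{r}$. A surjection of
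abelian pro-$2$ groups onto $\ZZ_{2}^{r}$ has a continuous homomorphic
section. Therefore the inclusion $\langle I_{0},\gamma\rangle \subset
\Gamma_{K}$ factors through $\Gamma_{K(C)}$, where $\theta$ vanishes.
\hfill $\Box$

\begin{lem} \label{lem-rank3}
If $H$ is not generated by two elements, then $\theta$ is split by a
biquadratic extension. In particular {\em (a)} holds.
\end{lem}
{\bf Proof.} Let $\Eb$ be the Jacobian of $\Cb$, and let $H_{0}
\subset H$ be the subgroup of translations. It is generated by two
elements, so $H \neq H_{0}$. The quotient $H/H_{0}$ is a $2$-subgroup
of $\op{Aut}(\Eb,0)$. As the characteristic is not $2$, it is
generated by an element $\zeta$ of order $2$ or $4$. Since $H$ is
abelian, $H_{0} \subset \ker(1-\zeta)$. When $\zeta$ has order $4$
this kernel has order $2$. Our assumption therefore forces
\[
\zeta = -1, \qquad H_{0} = \Eb[2].
\]
Choose $h \in H\setminus H_{0}$. It has four fixed points on $\Cb$,
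and $H_{0}$ permutes them simply transitively. Because $I$ is central,
$\Gamma_{K}$ also permutes these four points, and its action commutes
with that of $H_{0}$. The Klein four-group, acting regularly, is its
own centralizer in $S_{4}$. So there is a biquadratic extension $L/K$
such that $\Gamma_{L}$ fixes a point of $\Cb(\Fb)$.

The preimage of this point in $C(\Kb)$ is stable under $\Gamma_{L}$,
and is a torsor under $E_{1} = \ker(E(\Kb) \to \Eb(\Fb))$. Reduction
is bijective on $2$-torsion, so $E_{1}$ is uniquely $2$-divisible. The
class of $C_{L}$ comes from $H^{1}(L,E_{1})$, and hence has odd order.
The period and the index of a genus one curve have the same prime
factors \cite{lang-tate}. Thus $C_{L}$ has a closed point of odd
degree, and $\theta_{L} = 0$. \hfill $\Box$

\medskip

\noindent
Lemmas~\ref{lem-tate}, \ref{lem-lift} and \ref{lem-rank3} together
prove Proposition~\ref{prop-alternative}.

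\section{The sixteen-dimensional form} \label{sec-form}

We now construct a class for which both parts of
Proposition~\ref{prop-alternative} fail.

\subsection{The central code} \label{subsec-A}

Take $W = \FF_{2}^{4}$, with coordinates $v_{1},\ldots,v_{4}$. Recall
that on $\FF_{2}^{d}$ the values of a polynomial of degree less than
$d$ add up to $0$, while those of the product of all the coordinates
add up to $1$. Let $R \subset \FF_{2}^{W}$ be the five-dimensional
space of affine functions, and put
\[
Q = v_{1}v_{2} + v_{3}v_{4}, \qquad \cA = R \oplus \FF_{2}Q.
\]
The code $\cA$ is self-orthogonal, and $\tau$ vanishes on $R$. For
$\ell,\ell' \in R$ put
\[
\omega(\ell,\ell') = \tau(Q,\ell,\ell').
\]
Then $\omega(v_{1},v_{2}) = \omega(v_{3},v_{4}) = 1$, and $\omega$
vanishes on the other unordered pairs taken from
$1,v_{1},\ldots,v_{4}$. So $\omega$ is alternating of rank four, and
its radical consists of the constants.

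\begin{lem} \label{lem-A}
Let $N \subset \cA$ be a subspace of codimension at most two. Then $N$
contains a non-constant affine function, and there exist $f,g \in N$
and $h \in \cA$ with $\tau(f,g,h) = 1$.
\end{lem}
{\bf Proof.} We have $\dim(N\cap R) \geq 3$, so $N$ contains a
non-constant $\ell \in R$. If $N \subset R$, then $\omega$ does not
vanish on $N$, because its isotropic subspaces have dimension at most
three. In this case we can take $h = Q$. Otherwise $N$ contains an
element $f \in Q + R$. We then take $g = \ell$, and any $h \in R$ with
$\omega(\ell,h) = 1$. \hfill $\Box$

\subsection{Fifteen self-dual codes} \label{subsec-B}

Fix a non-zero vector $s \in W$, and put $(\partial_{s}f)(v) = f(v+s)
+ f(v)$. We identify the functions killed by $\partial_{s}$ with
functions on $W/s \cong \FF_{2}^{3}$. On this eight-dimensional space
we have the non-degenerate pairing
\[
b(g,h) = \sum_{v \in W/s} g(v)h(v).
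\]
Summing over the pairs $\{v,v+s\}$ gives
\begin{equation} \label{eq-pairs}
(f,g) = b(\partial_{s}f,g) \qquad \text{whenever } \partial_{s}g = 0.
\end{equation}
The function $\lambda = \partial_{s}Q$ is affine and non-constant,
with linear part $s_{2}v_{1} + s_{1}v_{2} + s_{4}v_{3} + s_{3}v_{4}$.
It follows that
\begin{equation} \label{eq-lambda}
\omega(\ell,\lambda) = \partial_{s}\ell \qquad \text{for all } \ell \in R,
\end{equation}
the right hand side being a constant.

Let $U$ be the orthogonal complement, with respect to $b$, of the
plane spanned by $1$ and $\lambda$. It has dimension six, and it
contains all affine functions on $W/s$. Define
\[
\cB_{s} = \cA + U.
\]
The operator $\partial_{s}$ maps $\cB_{s}$ onto the span of $1$ and
$\lambda$, with kernel $U$. Hence $\dim \cB_{s} = 8$. By
\eqref{eq-pairs}, $U$ is orthogonal to $\cB_{s}$ with respect to
$(\bullet,\bullet)$. Since $\cA$ is self-orthogonal, so is $\cB_{s}$.
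In particular $\cA \subset \cB_{s} \subset \cA^{\perp}$.

\begin{lem} \label{lem-B}
Let $N \subset \cB_{s}$ be a subspace of codimension at most two.
Suppose that $N$ contains an affine function $\ell$ with
$\partial_{s}\ell = 1$. Then $\tau$ does not vanish on $N$.
\end{lem}
{\bf Proof.} By \eqref{eq-pairs} we have $\tau(\ell,g,h) = b(g,h)$ for
all $g,h \in U$. Suppose that $\tau$ vanishes on $N$. Then $N\cap U$
is isotropic for $b$, and its dimension is at least four. Since $b$ is
non-degenerate on a space of dimension eight, $N\cap U$ has dimension
exactly four and is its own orthogonal complement.

This has two consequences. First, $\lambda \in N$, because $\lambda$
is orthogonal to $U$. Second, $N + U = \cB_{s}$, so that $Q + g \in N$
for some $g \in U$. But then \eqref{eq-lambda} gives
\[
\tau(\ell,Q+g,\lambda) = \omega(\ell,\lambda) + b(g,\lambda) = 1,
\]
a contradiction. \hfill $\Box$

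\subsection{Construction of the form} \label{subsec-construction}

Let $k$ be algebraically closed. We realize $\Spin_{16}$ as the spin
group of the sum of squares on $k^{W}$. A function $f \in \FF_{2}^{W}$
with $(f,1) = 0$ gives a diagonal matrix $(-1)^{f} \in SO_{16}(k)$.
Its lifts to the Clifford algebra are, up to sign, the product of the
basis vectors indexed by the support of $f$. So the commutator of
lifts of $(-1)^{f}$ and $(-1)^{g}$ is $(-1)^{(f,g)}$.

Let $S \subset \Spin_{16}(k)$ be the preimage of $\cA^{\perp}$. It is
a finite $2$-group. The preimage of $\cA$ is central in $S$, and the
preimage $B_{s}$ of $\cB_{s}$ is abelian.

Choose a faithful representation $V$ of $S$ over $k$, of dimension
$m$, and let $F$ be the perfect closure of $k(V)^{S}$. The extension
$k(V)/k(V)^{S}$ gives a homomorphism $\rho_{F} : \Gamma_{F} \to S$.
Put
\[
K = F(\!(t^{\Lambda})\!), \qquad \op{rank}\Lambda = 6.
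\]
Define $\rho_{I} : I \cong \ZZ_{2}^{6} \to S$ by sending a basis of
$I$ to lifts of a basis of $\cA$. The image of $\rho_{I}$ is central,
so by \eqref{eq-product} we obtain a homomorphism
\[
\rho = \rho_{I}\cdot\rho_{F} : \Gamma_{K} \to S \subset \Spin_{16}(k).
\]
Viewed as a cocycle, $\rho$ defines a $\Spin_{16}$-torsor $\xi$ over
$K$. If $\chi : \Gamma_{K} \to \cA^{\perp}$ is the composition of
$\rho$ with the projection, then the quadratic form of $\xi$ is $q =
q_{\chi}$. It lies in $I^{3}K$ by section~\ref{subsec-rost}(i), and we
set
\[
\theta = e_{3}(q) \in H^{3}(K).
\]

\begin{claim} \label{claim-restrictions}
\begin{itemize}
\item[(i)] We have $\chi(I) = \cA$, and the restriction of $\theta$ to
$I$ is $\chi^{*}\tau$.
\item[(ii)] For every non-zero $s \in W$ there is a continuous
homomorphism from $\Gamma_{s} = I\times\ZZ_{2}^{m}$ to $\Gamma_{K}$,
which is the identity on $I$, such that $\chi$ maps $\Gamma_{s}$ onto
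$\cB_{s}$ and the pullback of $\theta$ to $\Gamma_{s}$ is
$\chi^{*}\tau$.
\end{itemize}
\end{claim}
{\bf Proof.} For (i), apply Lemma~\ref{lem-e3} to the field
$\Fb(\!(t^{\Lambda})\!)$, whose absolute Galois group is $I$.

For (ii), choose coordinates $z_{1},\ldots,z_{m}$ on $V$ in which
$B_{s}$ acts diagonally. The field $k(V)^{B_{s}}$ is generated by the
invariant monomials. Their exponents form a sublattice $M \subset
\ZZ^{m}$, and $\ZZ^{m}/M$ is the character group of $B_{s}$. Embed
$\ZZ^{m}$ in $\RR$ and expand rational functions as Hahn series. This
embeds $k(V)^{B_{s}}$, and hence also $F$, in the perfect field
\[
F_{s} = k(\!(z^{M\otimes\ZZ_{(2)}})\!).
\]
By \eqref{eq-product}, $\Gamma_{F_{s}} \cong \ZZ_{2}^{m}$. Every
character of $\ZZ^{m}/M$ occurs as the action of an element of
$\Gamma_{F_{s}}$ on the monomials in $z_{1},\ldots,z_{m}$. So the
image of $\Gamma_{F_{s}}$ in $S$ is $B_{s}$, up to conjugation, and
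its image in $\cA^{\perp}$ is $\cB_{s}$. Now apply Lemma~\ref{lem-e3}
to the extension $F_{s}(\!(t^{\Lambda})\!)$ of $K$, whose absolute
Galois group is $I\times\Gamma_{F_{s}}$. \hfill $\Box$

\begin{prop} \label{prop-galois}
If a finite Galois extension $L/K$ splits $\theta$, then
$\op{Gal}(L/K)$ contains $(\ZZ/2)^{3}$.
\end{prop}
{\bf Proof.} Suppose not. Then every abelian $2$-subgroup of $D =
\op{Gal}(L/K)$ is generated by two elements. Let $I'$ be the kernel of
$I \to D$. The subspace $\chi(I') \subset \cA$ has codimension at most
two, so by Lemma~\ref{lem-A} it contains a non-constant affine
function $\ell$. Choose $s \in W$ with $\partial_{s}\ell = 1$.

Let $\Gamma'$ be the kernel of $\Gamma_{s} \to D$, and put $N =
\chi(\Gamma')$. Since $\Gamma_{s}$ is an abelian pro-$2$ group,
$\Gamma_{s}/\Gamma'$ is generated by two elements, and $N$ has
codimension at most two in $\cB_{s}$. Moreover $\ell \in N$, because
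$I' \subset \Gamma'$. On the other hand $\Gamma'$ maps into
$\Gamma_{L}$, so the pullback of $\theta$ to $\Gamma'$ is zero. By
Claim~\ref{claim-restrictions}(ii) this means that $\tau$ vanishes on
$N$, which contradicts Lemma~\ref{lem-B}. \hfill $\Box$

\begin{rem}
The order of the choices matters: $s$ is chosen after $L$. For a fixed
$s$, the form $\tau$ vanishes on the codimension two subspace $U
\subset \cB_{s}$. So over $F_{s}(\!(t^{\Lambda})\!)$ the class
$\theta$ {\em is} split by a biquadratic extension.
\end{rem}

\subsection{Proofs of the main theorems} \label{subsec-proofs}

\noindent
{\bf Proof of Theorem~\ref{Main-E8}.} Carry out the construction of
section~\ref{subsec-construction} over the algebraic closure of $k$,
and suppose that a genus one curve over $K$ splits $\theta$. We apply
Proposition~\ref{prop-alternative}.

A cyclic or dihedral group does not contain $(\ZZ/2)^{3}$. So
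alternative (a) is excluded by Proposition~\ref{prop-galois}.

In alternative (b), the subspace $N = \chi(I_{0}) \subset \cA$ has
codimension at most two. Take $f,g \in N$ and $h \in \cA$ as in
Lemma~\ref{lem-A}, and choose $\gamma \in I$ with $\chi(\gamma) = h$.
Then $\chi^{*}\tau$ does not vanish on $\langle I_{0},\gamma\rangle$.
By Claim~\ref{claim-restrictions}(i), neither does $\theta$. So (b) is
excluded too, and no genus one curve splits $\theta$.

Now let $C$ be any genus one curve over $K$. By
section~\ref{subsec-rost}(ii) and (iii), the $E_{8}$-torsor induced by
$\xi$ has Rost invariant $\theta$. This is non-zero over $K(C)$, so
$C$ does not split the torsor.

For the spin groups, note that $q$ is not hyperbolic over $K(C)$. Some
scalar multiple of $q$ has the form $q' \perp \langle -1\rangle$, with
$\dim q' = 15$. Given $n \geq 15$, add hyperbolic planes to $q$ or to
$q'$ to get a form of dimension $n$. By section~\ref{subsec-rost}(i),
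this form comes from a $\Spin_{n}$-torsor, which is non-trivial over
$K(C)$.

Finally, $\xi$ and $q$ are defined over a subfield $K_{0} \subset K$
which is finitely generated over $k$, and the torsors just described
can be constructed over $K_{0}$. A genus one curve over $K_{0}$
splitting $e_{3}(q)$, or one of these torsors, would give such a curve
over $K$ by base change. So we may replace $K$ by $K_{0}$. \hfill
$\Box$

\bigskip

\noindent
{\bf Proof of Theorem~\ref{Main-list}.} Theorem~\ref{Main-E8} gives
(i)~$\Rightarrow$~(ii). Torsors under $SL_{n}$ and $Sp_{2n}$ are
trivial, so Propositions~\ref{prop-spin} and \ref{prop-exceptional}
give the converse. \hfill $\Box$

\end{document}
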